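\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{titlesec}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\titleformat{\section}[hang]{\scshape\large\bfseries\filcenter}{\S\thesection}{4pt}{}
\titleformat{\subsection}[hang]{\scshape\bfseries}{\thesubsection.}{4pt}{}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\ent}{\mathbf{H}}
\newcommand{\mut}{\mathbf{I}}
\newcommand{\tdt}{\times\cdots\times}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
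\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\bias}{bias}

\begin{document}

\begin{center}
\Large\bfseries\scshape A polynomial inverse theorem for\\ Freiman multi-homomorphisms
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Fix a prime $p$ and a positive integer $k$. We prove that a Freiman multi-homomorphism defined on a subset of density $\delta\le 1/2$ of a product of $k$ vector spaces over $\F$ coincides with a global multiaffine map on a set of density $\delta^{O_{k,p}(1)}$. The best previous bound for general $k$ was quasipolynomial. As consequences we obtain:
\begin{itemize}
\item polynomial bounds in the inverse theorem for the $U^k(\F^n)$ norm, for every $k$ and every $p\ge k$,
\item polynomial bounds in the inverse theorem for approximate polynomials of degree less than $p$, and
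\item a stability theorem, with a linear loss in analytic rank, for approximate homomorphisms into spaces of multilinear maps (in any characteristic).
\end{itemize}
\end{abstract}

\section{Introduction}

All vector spaces in this paper are finite-dimensional over $\F$. An \emph{additive quadruple} is a quadruple with $y_1-y_2-y_3+y_4=0$, and a map $\phi$ \emph{respects} it if $\phi(y_1)-\phi(y_2)-\phi(y_3)+\phi(y_4)=0$. The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT1,GGMT2} has the following well-known formulation.

\begin{theorem}[Polynomial Freiman--Ruzsa theorem]\label{pfr}
Let $G$ and $H$ be vector spaces, let $A\subset G$ and let $0<\delta\le1/2$. If $\phi\colon A\to H$ respects at least $\delta|G|^3$ additive quadruples in $A$, then some affine map agrees with $\phi$ on at least $\delta^{O_p(1)}|G|$ elements of $A$.
\end{theorem}

Our aim is to extend this theorem, with its polynomial bound, to maps of any number of variables. The relevant class of maps was introduced by Gowers and Mili\'cevi\'c~\cite{GM}.

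\begin{defin}
Let $A\subset G_1\tdt G_k$. An additive quadruple is \emph{in direction $i$} if its four points differ only in the $i$th coordinate. A map $\phi\colon A\to H$ is a \emph{(Freiman) multi-homomorphism} if, for each $i$, it respects all additive quadruples of points of $A$ in direction $i$. A map on the whole product is \emph{multiaffine} if it is affine in each variable separately.
\end{defin}

\begin{theorem}[Polynomial inverse theorem for multi-homomorphisms]\label{main}
For every $k\in\mathbb{N}$ and every prime $p$ there is a constant $C_{k,p}$ with the following property. Let $0<\delta\le 1/2$, let $A\subset G_1\tdt G_k$ have density at least $\delta$, and let $\phi\colon A\to H$ be a multi-homomorphism. Then some multiaffine map $\Phi\colon G_1\tdt G_k\to H$ agrees with $\phi$ on at least $\delta^{C_{k,p}}|G_1|\cdots|G_k|$ points of $A$.
\end{theorem}

Gowers and Mili\'cevi\'c~\cite{GM} proved this with $\delta^{C_{k,p}}$ replaced by the reciprocal of a tower of $O_k(1)$ exponentials in $\delta^{-1}$. Mili\'cevi\'c~\cite{MilUk} recently improved the bound to $\exp(-\log^{O(1)}(2\delta^{-1}))$.

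\medskip
\noindent\textbf{Remark.} The set of agreement lies inside $A$, so Theorem~\ref{main} is best possible up to the value of $C_{k,p}$. The constant given by the proof is effective but very large, and we do not compute it.

\medskip
\noindent\textbf{Uniformity norms.} Write $\mathbb{D}$ for the closed unit disc, $\chi(t)=e^{2\pi i t/p}$ and $\partial_af(x)=f(x+a)\overline{f(x)}$. The uniformity norms of Gowers~\cite{Gow} are defined by
\[\|f\|_{U^k}^{2^k}=\ex_{x,a_1,\dots,a_k}\partial_{a_1}\cdots\partial_{a_k}f(x).\]
The inverse theorem for these norms on $\F^n$ is due to Bergelson, Tao and Ziegler~\cite{BTZ,TZ1,TZ2}. For $k\ge4$ and $p\ge k$, the first quantitative bounds were obtained in~\cite{GMU4,GM}, and quasipolynomial bounds in~\cite{MilU4,MilUk}. Polynomial bounds were known for $U^3$~\cite{GGMT1,GGMT2} and, very recently, for $U^4$, by work of Green and Peluse~\cite{GP}. (They also report an independent result for $U^4$ with $p\ge5$, due to Albinhassan, Kelbel, Mercuri and Michalewski.) Theorem~\ref{main} gives polynomial bounds for all $k$ in high characteristic.

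\begin{theorem}\label{uk}
Let $p\ge k\ge2$ and $0<\delta\le1/2$. If $f\colon\F^n\to\mathbb{D}$ satisfies $\|f\|_{U^k}\ge\delta$, then $|\ex_xf(x)\chi(P(x))|\ge\delta^{O_{k,p}(1)}$ for some polynomial $P\colon\F^n\to\F$ of degree at most $k-1$.
\end{theorem}

The assumption $p\ge k$ is used only to pass from a multilinear form to a polynomial. We do not treat uniformity norms in low characteristic.

\medskip
\noindent\textbf{Other applications.} Write $\Delta_af(x)=f(x+a)-f(x)$.

\begin{theorem}[Approximate polynomials]\label{poly}
Let $p>d\ge0$ and $0<\delta\le1/2$. Suppose that $f\colon G\to H$ satisfies $\Delta_{a_1}\cdots\Delta_{a_{d+1}}f(x)=0$ for at least $\delta|G|^{d+2}$ tuples $(x,a_1,\dots,a_{d+1})$. Then $f$ agrees with a polynomial map of degree at most $d$ on at least $\delta^{O_{d,p}(1)}|G|$ points.
\end{theorem}

For a product $Z$ of $d$ vector spaces, let $\Mult(Z)$ be the space of multilinear maps $Z\to H$. The \emph{rank} of $T\in\Mult(Z)$ is
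\[\rk T=-\log_p\mathbb{P}_{z\in Z}\big(T(z)=0\big).\]
This is the analytic rank of the associated $(d+1)$-linear form. For $d=1$ it is the usual rank.

\begin{theorem}[Approximate homomorphisms into multilinear maps]\label{tensor}
Let $r\ge1$, $0<\delta\le1$, $A\subset G$ and $f\colon A\to\Mult(Z)$. Suppose that $\rk(f(y_1)-f(y_2)-f(y_3)+f(y_4))\le r$ for at least $\delta|G|^3$ additive quadruples in $A$. Then there is an affine map $F\colon G\to\Mult(Z)$ such that $\rk(f(y)-F(y))=O_{d,p}(r)$ for at least $(\delta p^{-r})^{O_{d,p}(1)}|G|$ elements $y\in A$.
\end{theorem}

\noindent\textbf{Comparison with other works.} Maps that are additive up to errors of low rank were studied by Kazhdan and Ziegler~\cite{KZ}. The central result of Green and Peluse~\cite[Proposition 1.2]{GP} is essentially the case $d=1$ of Theorem~\ref{tensor}, with rank $O(r+\log\delta^{-1})$ in the conclusion. It corresponds to the case $k=2$ of Theorem~\ref{main}. They use an entropic covering theorem to capture the intersection of two independent random subspaces exactly. We capture such intersections only up to a small error, which is elementary and works for much more general configurations. The error is then removed by an induction on the density.

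From Mili\'cevi\'c~\cite{MilU4,MilUk} we take the use of systems of multilinear maps, and the idea of replacing a rank condition by a vanishing condition on subspaces attached to individual points. From~\cite{GM} we take the induction over down-sets, the argument of Lemma~\ref{last} and the route to Theorems~\ref{uk} and~\ref{poly}. The new ingredients are Theorems~\ref{simul} and~\ref{correct}. We need no Bogolyubov-type theorem, no regularity lemma and no comparison of partition rank with analytic rank. The main theorem of~\cite{GM} is used only for sets of constant density, to start the induction.

\section{Overview of proof and main ideas}

All logarithms are to base $p$. For $s\ge1$, let $K_k(s)$ be the least number $K\ge s$ such that every multi-homomorphism in $k$ variables, on a set of density at least $p^{-s}$, agrees with a multiaffine map on a set of density at least $p^{-K}$. The function $K_k$ is non-decreasing, and it is finite by the main theorem of~\cite{GM}. Theorem~\ref{main} amounts to the bound $K_k(s)=O(s)$. Assuming this bound for fewer than $k$ variables, we shall prove that
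\begin{equation}\label{recur}
K_k(s)\le C_1K_k(C_1\eps s)+C_2(\eps)s\qquad\text{whenever }0<\eps\le1\text{ and }\eps s\ge1.
\end{equation}
Here $C_1$ does not depend on $\eps$. This is the only feature of the constants that matters, and $C_2(\eps)$ may be as large as we like. The proof has three steps.

\begin{itemize}
\item[\textbf{Step 1.}] We prove a version of Theorem~\ref{pfr} for a family of maps, in which the loss in the family is independent of the density in the domain. We use it to linearize a map $G\to\Mult(Z)$ that is additive up to rank $r$ on a proportion $p^{-s}$ of the additive quadruples. The resulting error is governed by $K_{d+1}(O(r))$, even when $s$ is much larger than $r$.

\item[\textbf{Step 2.}] We prove a correction theorem. Suppose that a map from $G_1\tdt G_n$ to $\Mult(V\times Z)$ is multiaffine, on many grids, modulo subspaces of $V^*$ of dimension $O(s)$ attached to the points involved. Then it can be corrected so as to be multiaffine up to rank $O(\eps s)$. The main tool is a resampling lemma, which allows us to substitute one variable for another in statements about these subspaces.

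\item[\textbf{Step 3.}] We move the variables of $\phi$ one at a time into the target, using Step 1 and the inductive hypothesis. Each move creates errors of rank $O_\eps(s)$, and Step 2 reduces them to $O(\eps s)$. When one variable remains, Step 1 calls on $K_k$ itself, but only at the scale $O(\eps s)$. This gives~\eqref{recur}.
\end{itemize}

\noindent\textbf{Organization of the paper.} Section~\ref{secprelim} collects notation and standard facts. The three steps occupy Sections~\ref{secsimul}, \ref{seccorrect} and~\ref{sectogether}, and the applications are deduced in Section~\ref{secapps}.

\section{Preliminaries}\label{secprelim}

\noindent\textbf{Notation.} We write $[n]=\{1,\dots,n\}$ and $G_I=\prod_{i\in I}G_i$. Implicit constants may depend on $p$ and on the total number $k$ of variables. Any dependence on $\eps$ is shown by a subscript. An empty product $Z$ is a single point. In that case $\Mult(Z)=H$, and every non-zero element has infinite rank.

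Suppose that $\pi\colon\Omega\to\Omega'$ has fibres of equal size and that $X\subset\Omega$ has density $\alpha$. A point of $\Omega'$ is \emph{popular} if $X$ has density at least $\alpha/2$ in its fibre. The popular points have density at least $\alpha/2$. If $P$ is a set of popular points of density $\beta$, then $X\cap\pi^{-1}(P)$ has density at least $\alpha\beta/2$.

\subsection{Rank}

Lovett~\cite{Lov} proved that analytic rank is subadditive, that is, $\rk(T+T')\le\rk T+\rk T'$. We use this without comment. The \emph{multilinear part} $\Phi^{\mathrm{ml}}$ of a multiaffine map $\Phi$ is obtained by taking the linear part in each variable in turn. An affine map has no more zeros than its linear part, so
\begin{equation}\label{mlpart}
\mathbb{P}_z\big(\Phi(z)=0\big)\le p^{-\rk\Phi^{\mathrm{ml}}}.
\end{equation}

Let $V$ be a vector space, $T\in\Mult(V\times Z)$ and $U\le V^*$. The \emph{rank of $T$ modulo $U$}, written $\rk_UT$, is the rank of the restriction of $T$ to $U^\perp\times Z$. If this restriction is zero, we say that $T$ is \emph{carried by} $U$. For a linear map $P$ into $V$, we write $T\circ P$ for the map $(v,z)\mapsto T(Pv,z)$.

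\begin{lemma}\label{rank}
Let $T\in\Mult(V\times Z)$ and $U,U'\le V^*$.
\begin{itemize}
\item[\textbf{(i)}] $\rk_{U'}T\le\rk_UT+\dim((U+U')/U')$.
\item[\textbf{(ii)}] If $P$ takes values in $U^\perp$, then $\rk(T\circ P)\le\rk_UT$.
\item[\textbf{(iii)}] $\rk_{U\cap U'}T\le\rk_UT+\rk_{U'}T$.
\item[\textbf{(iv)}] There is a map $N$ carried by $U$ such that $\rk_{U'}(T-N)\le\rk_{U+U'}T$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) hold for linear maps. They follow in general because $p^{-\rk_UT}=\ex_zp^{-\rk_UT(\cdot,z)}$. For (iii), write the identity map of $U^\perp+U'^\perp$ as the sum of linear maps into $U^\perp$ and into $U'^\perp$, and apply (ii). For (iv), choose a projection $P$ of $V$ onto $U^\perp$ that maps $U'^\perp$ into $U^\perp\cap U'^\perp$, and put $N=T-T\circ P$.
\end{proof}

\subsection{Grids and additive quadruples}

Fix an integer $M$, sufficiently large in terms of $k$, and a vector space $E$ with basis $e_0,\dots,e_M$. A \emph{grid} in $G_{[n]}$ is a tuple $x=(x_1,\dots,x_n)$ of linear maps $x_i\colon E\to G_i$. The grids form a vector space $\Omega_n$. A \emph{formal point} is an element $u\in E^n$, and its value on $x$ is $x(u)=(x_1(u_1),\dots,x_n(u_n))$. For $m\le M$, let
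\[B_m=\Big\{e_0+\sum_{j\in J}e_j:J\subset[m]\Big\}.\]
A \emph{relation} on $B_m^n$ is a function $\lambda\colon B_m^n\to\F$ with $\sum_u\lambda(u)\,u_1\otimes\dots\otimes u_n=0$. The basic example is a \emph{square in direction $i$}. It takes the values $1,-1,-1,1$ on four points that agree outside the $i$th coordinate and have $i$th coordinates $v,\,v+e,\,v+e',\,v+e+e'$, where $e,e'$ are distinct elements of $\{e_1,\dots,e_m\}$.

\begin{lemma}\label{grids}
The squares span the space of relations. If $A\subset G_{[n]}$ has density $\alpha$, then $x(B_m^n)\subset A$ for a proportion at least $\alpha^{2^{mn}}$ of the grids $x$.
\end{lemma}

\begin{proof}
Modulo squares, each point is a combination of points with all coordinates in $\{e_0,e_0+e_1,\dots,e_0+e_m\}$. The tensors of the latter points are linearly independent. The second assertion follows from $m$ applications of the Cauchy--Schwarz inequality in each direction.
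\end{proof}

\begin{lemma}\label{four}
Let $A\subset G$ and $f_1,\dots,f_4\colon G\to\Mult(Z)$. Suppose that a proportion $\alpha$ of the triples $(y,a,b)\in G^3$ satisfy
\begin{equation}\label{fourhyp}
y\in A\quad\text{and}\quad\rk\big(f_1(y)-f_2(y+a)-f_3(y+b)+f_4(y+a+b)\big)\le r.
\end{equation}
Then $\rk(f_1(y_1)-f_1(y_2)-f_1(y_3)+f_1(y_4))\le4r$ for at least $\alpha^4|G|^3$ additive quadruples in $A$.
\end{lemma}

\begin{proof}
Put $u=y+a$, $v=y+b$ and $c=y+a+b$. For some $c$, the pairs $(u,v)$ satisfying~\eqref{fourhyp} form a bipartite graph of density at least $\alpha$. It has at least $\alpha^4|G|^4$ labelled, possibly degenerate, $4$-cycles. The values of $u+v-c$ on the edges of such a cycle form a quadruple of the required kind, and each quadruple arises at most $|G|$ times.
\end{proof}

\begin{lemma}\label{hered}
Let $s\ge1$, let $A\subset G_{[n]}$ have density at least $p^{-s}$, and let $\phi\colon A\to H$. Suppose that whenever $A'\subset A$ has density $\alpha$ in $G_{[n]}$, a proportion at least $(\alpha p^{-s})^{O(1)}$ of the additive quadruples in each direction lie in $A'$ and are respected by $\phi$. Then $\phi$ is a multi-homomorphism on a subset of $A$ of density $p^{-O(s)}$.
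\end{lemma}

\begin{proof}
Treat the directions in turn. If the current set has density $p^{-O(s)}$, then a proportion $p^{-O(s)}$ of the lines in the next direction contain a proportion $p^{-O(s)}$ of respected quadruples from that set. Apply Theorem~\ref{pfr} on each of these lines and keep the points of agreement.
\end{proof}

\subsection{Entropy}

We write $\ent$ for Shannon entropy and $\mut$ for mutual information, both to base $p$. The entropic Ruzsa distance is $\mathrm{d}[X;Y]=\ent[X'-Y']-\frac12\ent[X]-\frac12\ent[Y]$, where $X',Y'$ are independent copies of $X,Y$. We quote two results on random variables in a vector space. The first is the entropic Balog--Szemer\'edi--Gowers lemma, in the form of~\cite[Lemma A.2]{GGMT1}.

\begin{lemma}\label{bsg}
For any pair $(X,Y)$, with $D=X+Y$, we have
\[\sum_t\mathbb{P}(D=t)\,\mathrm{d}\big[(X\mid D=t);(Y\mid D=t)\big]\le3\mut[X:Y]+2\ent[D]-\ent[X]-\ent[Y].\]
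\end{lemma}

The second is the entropic polynomial Freiman--Ruzsa theorem~\cite{GGMT2}. Its left-hand side is the distance from $X$ to the uniform distribution on $\Gamma$.

\begin{theorem}\label{epfr}
For any $X$ and $Y$ there is a subspace $\Gamma$ such that
\[\ent[X\bmod\Gamma]+\tfrac12\dim\Gamma-\tfrac12\ent[X]=O\big(\mathrm{d}[X;Y]\big).\]
\end{theorem}

We also use submodularity of entropy, in the form
\begin{equation}\label{submod}
\ent[X\bmod(\Gamma\cap\Gamma')]+\ent[X\bmod(\Gamma+\Gamma')]\le\ent[X\bmod\Gamma]+\ent[X\bmod\Gamma'].
\end{equation}

\section{A simultaneous Freiman--Ruzsa theorem}\label{secsimul}

\subsection{Families of approximate homomorphisms}

The point of the next theorem is that the proportion of indices $z$ in its conclusion does not depend on $s$.

\begin{theorem}\label{simul}
Let $1\le r\le s$, let $A\subset G$, and let $(g_z)_{z\in Z}$ be a finite non-empty family of maps $A\to H$. Suppose that there are at least $p^{-s}|G|^3$ additive quadruples in $A$ each of which is respected by $g_z$ for at least $p^{-r}|Z|$ indices $z$. Then there exist affine maps $\ell_z\colon G\to H$ and a set $A'\subset A$ of size at least $p^{-O(s)}|G|$ such that
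\[\mathbb{P}_{z\in Z}\big(g_z(y)=\ell_z(y)\big)\ge p^{-O(r)}\qquad\text{for every }y\in A'.\]
\end{theorem}

\begin{proof}
We sample about $s/r$ indices and approximate the corresponding maps by linear maps, with errors of total entropy $O(s)$. We arrange that each approximation is chosen before the later indices are revealed. The chain rule then finds an index that costs only $O(r)$.

Put $\nu=\dim G$ and $q=\lceil s/r\rceil$, so that $qr\le2s$. Let $Q=(y_1,y_2,y_3,y_4)$ be uniform among the given quadruples. Conditionally on $Q$, choose $z_1,\dots,z_{2q}$ independently and uniformly from the set $Z(Q)$ of those $z$ for which $g_z$ respects $Q$. Since $|Z(Q)|\ge p^{-r}|Z|$, we have
\begin{equation}\label{leak}
\mut[Q:z_j\mid\cP]\le r\quad\text{whenever $\cP$ is a function of }(Q,z_1,\dots,z_{j-1}).
\end{equation}
Hence $\ent[Q\mid z_1,\dots,z_j]\ge3\nu-5s$ for $j\le 2q$. Writing $\cC_j=(y_3,y_4,z_1,\dots,z_j)$, we deduce that $\ent[y_1\mid\cC_j]\ge\nu-5s$.

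\medskip
\noindent\textbf{Step 1. A functional on subspaces.} For $J\subset[j]$, let $Y_J=(y_1,(g_{z_i}(y_1))_{i\in J})\in G\times H^J$. If $\Gamma\le G\times H^J$ is a subspace determined by $\cC_j$, set
\[\tau_j(J,\Gamma)=\ent[Y_J\bmod\Gamma\mid\cC_j]+\tfrac12\ex(\dim\Gamma-\nu).\]
The $z_i$ are exchangeable, so the minimum over $\Gamma$ depends only on $|J|$ and $j$. Call it $\tau(|J|,j)$. As $\ent[Y_J\bmod\Gamma\mid\cC_j]+\ex\dim\Gamma\ge\nu-5s$, we have
\begin{equation}\label{taulow}
\tau_j(J,\Gamma)\ge\tfrac12\ent[Y_J\bmod\Gamma\mid\cC_j]-3s.
\end{equation}
Suppose that $J'$ is $J$ with one element removed. Let $\Gamma'$ and $N\le H$ be the image and kernel of the projection of $\Gamma$ to $G\times H^{J'}$. Then
\begin{equation}\label{tauproj}
\tau_j(J,\Gamma)\ge\tau_j(J',\Gamma')+\tfrac12\ex\dim N,\qquad\text{with equality if }N=H.
\end{equation}
In particular, $\tau(i,j)$ is non-decreasing in $i$.

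We claim that $\tau(j,j)\le O(s)$. Let $\mathbf z=(z_1,\dots,z_j)$, and let $Y^{(1)},\dots,Y^{(4)}$ be formed from $y_1,\dots,y_4$ in the way that $Y_{[j]}$ is formed from $y_1$. Then $D=Y^{(1)}-Y^{(2)}$ equals $Y^{(3)}-Y^{(4)}$, so
\[\ent[D\mid\mathbf z]\le\mut[(y_1,y_2):(y_3,y_4)\mid\mathbf z]\le\nu+5s.\]
Also $\mut[Y^{(1)}:Y^{(2)}\mid\mathbf z]\le5s$ and $\ent[Y^{(i)}\mid\mathbf z]\ge\nu-5s$. For each value of $\mathbf z$, apply Lemma~\ref{bsg} to $(Y^{(1)},-Y^{(2)})$, and then apply Theorem~\ref{epfr} for each value of $D$. Since $\ent[Y^{(1)}\mid D,\mathbf z]\le\nu$, we obtain a subspace $\Gamma$, determined by $(D,\mathbf z)$, with
\[\ent[Y^{(1)}\bmod\Gamma\mid D,\mathbf z]+\tfrac12\ex(\dim\Gamma-\nu)\le O(s).\]
The claim follows because $\cC_j$ determines $(D,\mathbf z)$. Thus $|\tau(i,j)|=O(s)$ for $0\le i\le j\le2q$.

\medskip
\noindent\textbf{Step 2. Choosing the subspaces one at a time.} The increments $\tau(i,j)-\tau(i-1,j)$ are non-negative, and their sum over $1\le i\le j\le2q$ is $O(qs)$. So there is $t\in\{0,\dots,q-1\}$ for which the numbers
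\[\gamma_i=\tau(i,t+i)-\tau(i-1,t+i),\qquad i\in[q],\]
have sum $O(s)$. For $0\le i\le q$, write $J_i=\{t+1,\dots,t+i\}$ and $\cD_i=\cC_{t+i}$, and let $\Gamma_i$ minimize $\tau_{t+i}(J_i,\cdot)$. For $i\ge 1$, let $N_i$ be the kernel of the projection of $\Gamma_i$ to $G\times H^{J_{i-1}}$. By~\eqref{tauproj}, $\ex\dim N_i\le2\gamma_i$.

Define $\Lambda_0=\Gamma_0$ and $\Lambda_i=\Gamma_i\cap(\Lambda_{i-1}\times H)$. We may write $\Gamma_i+(\Lambda_{i-1}\times H)=\Lambda'\times H$. By~\eqref{submod} and the equality case of~\eqref{tauproj},
\begin{align*}
\tau_{t+i}(J_i,\Lambda_i)&\le\tau(i,t+i)+\tau_{t+i}(J_{i-1},\Lambda_{i-1})-\tau_{t+i}(J_{i-1},\Lambda')\\
&\le\tau_{t+i-1}(J_{i-1},\Lambda_{i-1})+\gamma_i.
\end{align*}
The second line uses $\tau_{t+i}(J_{i-1},\Lambda')\ge\tau(i-1,t+i)$ and the fact that conditioning does not increase entropy. Summing over $i$ and using~\eqref{taulow}, we find that $\ent[Y_{J_q}\bmod\Lambda_q\mid\cD_q]=O(s)$.

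Choose linear maps $\psi_i\colon G\times H^{J_{i-1}}\to H$, determined by $\cD_i$, such that $v-\psi_i(u)\in N_i$ for all $(u,v)\in\Gamma_i$. Put
\[\xi_i=g_{z_{t+i}}(y_1)-\psi_i(Y_{J_{i-1}}),\qquad h_i=\ent[\xi_1,\dots,\xi_i\mid\cD_i].\]
The space $\Lambda_q$ projects into each $\Gamma_i$. So, given $\cD_q$, the coset $Y_{J_q}\bmod\Lambda_q$ determines every $\xi_i\bmod N_i$. Therefore $h_q\le O(s)+\sum_i\ex\dim N_i=O(s)$.

\medskip
\noindent\textbf{Step 3. Selecting an index.} Let $\cP_i=(\xi_1,\dots,\xi_{i-1},\cD_{i-1})$. Given $\cD_{i-1}$, the variables $\xi_1,\dots,\xi_{i-1}$ are functions of $Q$. Hence~\eqref{leak} and the chain rule give
\[h_i\ge h_{i-1}-r+\ent[\xi_i\mid\cP_i,z_{t+i}].\]
It follows that every $h_i$ is $O(s)$, and that for some $i$ the last term is at most $h_q/q+r=O(r)$. Fix this $i$, and write $\cP=\cP_i$ and $z=z_{t+i}$. By recursive substitution, $Y_{J_{i-1}}$ is a linear function of $(y_1,\xi_1,\dots,\xi_{i-1})$ whose coefficients are determined by $\cD_{i-1}$. So $\xi_i=g_z(y_1)-\ell_{\cP,z}(y_1)$ for an affine map $\ell_{\cP,z}\colon G\to H$ determined by $(\cP,z)$. We have shown that
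\[\ent[g_z(y_1)-\ell_{\cP,z}(y_1)\mid\cP,z]\le Cr\qquad\text{and}\qquad\ent[y_1\mid\cP]\ge\nu-5s-h_{i-1}\ge\nu-O(s),\]
where $1\le C=O(1)$.

Let $\mathcal L(\cP,z)$ be the set of values of $\xi_i$ whose conditional probability given $(\cP,z)$ is at least $p^{-4Cr}$. (For pairs $(\cP,z)$ of probability zero, take the empty set and any $\ell_{\cP,z}$.) It has at most $p^{4Cr}$ elements, and by Markov's inequality it contains $\xi_i$ with probability at least $3/4$. Let $A_\cP$ be the set of $y\in A$ such that $g_z(y)-\ell_{\cP,z}(y)\in\mathcal L(\cP,z)$ for at least $\frac12p^{-r}|Z|$ indices $z$. Given $(Q,\cP)$, the index $z$ is uniform on $Z(Q)$. Hence $y_1\in A_\cP$ with probability at least $1/2$. If every $A_\cP$ has size at most $p^{\nu-\sigma}$, then $\ent[y_1\mid\cP]\le1+\nu-\sigma/2$. We may therefore fix a value of $\cP$ with $|A_\cP|\ge p^{-O(s)}|G|$.

Finally, put $\ell_z=\ell_{\cP,z}+c_z$, where $c_z$ is chosen uniformly from $\mathcal L(\cP,z)$, or is zero if that set is empty. For some choice of the $c_z$, the equality $g_z(y)=\ell_z(y)$ holds on a subset of $A_\cP\times Z$ of density $p^{-O(r)}$. Let $A'$ be the set of popular $y$.
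\end{proof}

\subsection{Linearizing one variable}

\begin{proposition}\label{linearize}
Let $1\le r\le s$ and let $Z$ be a product of $d\ge0$ vector spaces. Let $A\subset G$ and $f_1,\dots,f_4\colon G\to\Mult(Z)$, and suppose that~\eqref{fourhyp} holds for at least $p^{-s}|G|^3$ triples. Then there is an affine map $F\colon G\to\Mult(Z)$ such that $\rk(f_1(y)-F(y))=O(\kappa)$ for at least $p^{-O(s+\kappa)}|G|$ elements $y\in A$, where $\kappa=K_{d+1}(O(r))\ge r$.
\end{proposition}

\begin{proof}
By Lemma~\ref{four}, Theorem~\ref{simul} applies to the maps $g_z(y)=f_1(y)(z)$, with parameters $4r$ and $4s$. Let $A'$ and $\ell_z$ be as in its conclusion. Choose an affine subspace $W\subset G$ that maximizes $|A'\cap W|/|W|^{1/2}$, and put $B=A'\cap W$. (This is the familiar passage to a spread set; compare~\cite{KM}.) Then $|B|\ge|A'|^2/|G|\ge p^{-O(s)}|G|$, and every affine subspace $W'\subset W$ satisfies
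\begin{equation}\label{spread}
|W'|/|W|\ge\big(|B\cap W'|/|B|\big)^2.
\end{equation}
Let $B_z=\{y\in B:f_1(y)(z)=\ell_z(y)\}$. There is a set $Z'\subset Z$ of density $p^{-O(r)}$ such that $|B_z|\ge p^{-O(r)}|B|$ for all $z\in Z'$.

Consider the map $\psi(y,z)=\ell_z(y)$ on $W\times Z$. Apply Lemma~\ref{grids} to the sets $\{z\in Z':y\in B_z\}$ and use convexity. We find that for a proportion $p^{-O(r)}$ of the grids $x$ in $Z$, we have $x(B_2^d)\subset Z'$ and the set $\bigcap_{u\in B_2^d}B_{x(u)}$ has density $p^{-O(r)}$ in $B$. Each $f_1(y)$ is multilinear, so this set lies in the affine subspace
\[\Big\{y\in W:\sum_u\lambda(u)\psi(y,x(u))=0\text{ for all relations $\lambda$ on }B_2^d\Big\}.\]
By~\eqref{spread}, this subspace has density $p^{-O(r)}$ in $W$. Taking the popular values of $(y,x(e_0,\dots,e_0))$, we obtain a set $D\subset W\times Z'$, of density $p^{-O(r)}$ in $W\times Z$, with the following property. For every point of $D$ and every direction, $\psi$ respects a proportion $p^{-O(r)}$ of the additive quadruples in that direction that begin at that point. (In the direction of $W$ it respects them all.)

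Lemma~\ref{four} for $H$-valued maps, applied on each line, shows that $\psi|_D$ satisfies the hypothesis of Lemma~\ref{hered} with parameter $O(r)$. So $\psi$ is a multi-homomorphism on a subset of $W\times Z'$ of density $p^{-O(r)}$ in $W\times Z$. By the definition of $\kappa$, it agrees with a multiaffine map $\Phi$ on a subset of $W\times Z'$ of density at least $p^{-\kappa}$ in $W\times Z$. Extend $\Phi$ to a multiaffine map on $G\times Z$.

For at least $\frac12p^{-\kappa}|Z|$ elements $z\in Z'$, the affine map $\ell_z-\Phi(\cdot,z)$ vanishes on at least $\frac12p^{-\kappa}|W|$ points of $W$. It then takes at most $2p^\kappa$ values on $W$, and in particular on $B_z$. By the Cauchy--Schwarz inequality,
\[f_1(y)(z)-\Phi(y,z)=f_1(y')(z)-\Phi(y',z)\]
for a proportion $p^{-O(\kappa)}$ of the triples $(y,y',z)\in B\times B\times Z$. Fix a value of $y'$ that achieves this proportion, and set
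\[F(y)=f_1(y')+\Phi(y,\cdot)^{\mathrm{ml}}-\Phi(y',\cdot)^{\mathrm{ml}}.\]
By~\eqref{mlpart}, we have $\rk(f_1(y)-F(y))=O(\kappa)$ for every popular $y\in B$.
\end{proof}

\section{Correcting maps that are multiaffine modulo subspaces}\label{seccorrect}

In this section and the next we fix $0<\eps\le1$ and $s$ with $\eps s\ge1$. A rank is \emph{small} if it is $O(\eps s)$. A set is \emph{dense} if its density is at least $p^{-O_\eps(s)}$. To \emph{shrink} a dense set is to replace it by a dense subset. The constants in our conclusions may depend on those in the hypotheses, with one restriction: the constant implicit in `small' depends only on $p$, $k$ and earlier constants implicit in `small'. This restriction will be met because every argument consists of a number of operations bounded in terms of $p$ and $k$, and each operation adds together small ranks or adds $O(\eps s)$ to one.

We work in the following setting. We are given a finite non-empty set $\Theta$ of parameters and a dense set $X\subset\Theta\times\Omega_n$. For each $\theta\in\Theta$ and $y\in G_{[n]}$ we are given a subspace $U(\theta,y)\le V^*$ of dimension $O_\eps(s)$. For a set $L$ of formal points and a set $S\subset G_{[n]}$ of \emph{shifts}, define
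\[U_S[L](\theta,x)=\sum_{u\in L}\sum_{c\in S}U(\theta,x(u)+c).\]
Sets of shifts always have size $O_\eps(1)$, and they do not depend on $(\theta,x)$. We usually omit $(\theta,x)$ from the notation. For a function $T\colon X\to\Mult(V\times Z)$, we write
\[T\in\langle L\rangle\]
if there is a set $S$ of shifts such that $T$ has small rank modulo $U_S[L]$ at every point of $X$. Such a statement remains true if we shrink $X$ or enlarge $S$ or $L$. It is also preserved by bounded linear combinations. Commas inside $\langle\cdot\rangle$ denote unions.

The \emph{support} of a formal point is the set of its non-zero coordinates. For $K\subset[n]$, let $u|_K$ be $u$ with the coordinates outside $K$ replaced by zero, and use the same notation for points of $G_{[n]}$. Put $L^\downarrow=\{u|_K:u\in L,\ K\subset[n]\}$. For a family $\cG$ of subsets of $[n]$, let $E_\cG$ be the set of formal points whose support belongs to $\cG$. A \emph{down-set} is a family closed under taking subsets.

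\subsection{Substitutions}

A \emph{substitution} is a tuple $\rho=(\rho_1,\dots,\rho_n)$ of linear maps $E\to E$. It acts coordinatewise on formal points, and it sends a grid $x$ to the grid $x\circ\rho$. Substitutions cannot enlarge supports, so they map $E_\cG$ into itself whenever $\cG$ is a down-set. Our use of them was suggested by Pirashvili's vanishing lemma for functor categories~\cite{Pir}, although no such theory is needed.

\begin{lemma}[Resampling lemma]\label{resample}
Let $L$ and $L'$ be sets of formal points, let $S$ be a set of shifts, and let $\rho$ be a substitution that fixes every point of $L$. Then, after shrinking $X$, there is a set $S'$ of shifts such that $U_S[L]\cap U_S[L']$ has dimension at most $\eps s$ modulo $U_{S'}[\rho L']$ throughout $X$.
\end{lemma}

\begin{proof}
Write $R=U_S[L]\cap U_S[L']$. Choose a positive integer $q=O_\eps(1)$ such that $\dim U_S[L]\le q\eps s$ everywhere. Let $\Omega^0$ be the space of grids that vanish on $L$. Consider the tuples $(\theta,x^1,\dots,x^q)$ in which the $x^i$ lie in a common coset of $\Omega^0$. By convexity, a dense set of these tuples have $(\theta,x^i)\in X$ for all $i$.

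For such a tuple, the spaces $R(\theta,x^i)$ all lie in the single space $U_S[L](\theta,x^1)$. So for some $j$, the space $R(\theta,x^j)$ has dimension at most $\eps s$ modulo $\sum_{i<j}R(\theta,x^i)$. Fix the most common value of $j$ and discard the later grids. Put $x=x^j$ and $t^i=x^i-x\circ\rho$ for $i<j$. Since $x\circ\rho-x\in\Omega^0$, this change of variables is a bijection onto $\Theta\times\Omega_n\times(\Omega^0)^{j-1}$. By averaging, we may fix the $t^i$ so that a dense set of pairs $(\theta,x)\in X$ remains. Now $x^i(u)=x(\rho u)+t^i(u)$ for every $u$. Hence $R(\theta,x^i)\le U_{S'}[\rho L'](\theta,x)$ for $i<j$, where $S'=\{c+t^i(u):c\in S,\ u\in L',\ i<j\}$.
\end{proof}

\begin{corollary}\label{subst}
Let $L,L',L_0$ be sets of formal points. Suppose that $\rho$ fixes every point of $L$ and maps $L_0$ into itself. If $T\in\langle L,L_0\rangle$ and $T\in\langle L',L_0\rangle$, then $T\in\langle\rho L',L_0\rangle$ after shrinking $X$.
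\end{corollary}

\begin{proof}
Choose $S$ that serves for both hypotheses. By Lemma~\ref{rank}(iii), $T$ has small rank modulo
\[U_S[L\cup L_0]\cap U_S[L'\cup L_0]=\big(U_S[L]\cap U_S[L'\cup L_0]\big)+U_S[L_0].\]
Apply Lemma~\ref{resample} and Lemma~\ref{rank}(i).
\end{proof}

\begin{corollary}\label{types}
Let $\cG$ be a down-set. If $T\in\langle L^\downarrow\rangle$ and $T\in\langle E_\cG\rangle$, then $T\in\langle L^\downarrow\cap E_\cG\rangle$ after shrinking $X$.
\end{corollary}

\begin{proof}
Suppose that $T\in\langle L^\downarrow\cap E_\cG,E_\cH\rangle$ for a non-empty down-set $\cH\subset\cG$, as is the case for $\cH=\cG$. Let $K$ be maximal in $\cH$, and put $L_0=(L^\downarrow\cap E_\cG)\cup E_{\cH\setminus\{K\}}$. The substitution $u\mapsto u|_K$ fixes every point of $E_{\{K\}}$, and it maps both $L^\downarrow$ and $L_0$ into $L_0$. So $T\in\langle L_0\rangle$ by Corollary~\ref{subst}. Repeat until $\cH$ is empty.
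\end{proof}

\subsection{The correction theorem}

A \emph{system on $B_m^n$} is a family of maps $f_u\colon\Theta\times G_{[n]}\to\Mult(V\times Z)$, one for each $u\in B_m^n$. We abbreviate the function $(\theta,x)\mapsto f_u(\theta,x(u))$ to $f(u)$. For a relation $\lambda$ we write $f(\lambda)=\sum_u\lambda(u)f(u)$. The system is \emph{controlled} if $f(\lambda)\in\langle(\supp\lambda)^\downarrow\rangle$ for every relation $\lambda$.

\begin{theorem}[Correction theorem]\label{correct}
For every $n\ge0$ there is an integer $c(n)\ge0$, depending on $n$ only, such that the following holds. Let $m+c(n)\le M$, and let $f$ be a controlled system on $B_{m+c(n)}^n$. Then, after shrinking $X$, there is a system $g$ on $B_m^n$ such that
\begin{itemize}
\item[\textbf{(i)}] $g(u)-f(u)\in\langle\{u\}^\downarrow\rangle$ for every $u\in B_m^n$, and
\item[\textbf{(ii)}] $g(\lambda)$ has small rank throughout $X$, for every relation $\lambda$ on $B_m^n$.
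\end{itemize}
\end{theorem}

The proof is by induction on $n$, and the parameter set $\Theta$ is present for the sake of this induction. When $n=0$ there are no non-zero relations, so we take $c(0)=0$ and $g=f$. Now let $n\ge1$ and assume the theorem for fewer than $n$ variables. The work lies in the next proposition.

\begin{proposition}\label{onestep}
Let $I\ne\emptyset$ be a maximal member of a down-set $\cG$ of subsets of $[n]$. Put $\cH=\cG\setminus\{I\}$, $J=[n]\setminus I$ and $m'=m+c(|J|)+3$, and assume that $m'\le M$. Let $f$ be a controlled system on $B_{m'}^n$ with $f(\lambda)\in\langle E_\cG\rangle$ for all relations $\lambda$. Then, after shrinking $X$, there is a system $g$ on $B_m^n$ such that $g(u)-f(u)\in\langle u|_I\rangle$ for all $u$, and $g(\lambda)\in\langle E_\cH\rangle$ for all relations $\lambda$ on $B_m^n$.
\end{proposition}

\begin{proof}
We shrink $X$ whenever we use one of the preceding results. Write $\cO=E_\cH$. Write formal points as $(y,w)\in E^I\times E^J$, and identify $y$ with $(y,0)$. By Corollary~\ref{types}, every relation $\lambda$ on $B_{m'}^n$ satisfies
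\begin{equation}\label{basic}
f(\lambda)\in\big\langle\{u|_I:u\in\supp\lambda\},\ \cO\cap(\supp\lambda)^\downarrow\big\rangle.
\end{equation}
Fix a set $S$ of shifts that serves in~\eqref{basic} for all $\lambda$.

Let $h=e_{m+1}$, $a=e_{m+2}$ and $b=e_{m+3}$. Let $\alpha\in E^I$ have all coordinates equal to $e_0+a$, and let $\beta\in E^I$ have all coordinates equal to $e_0+b$. For $\omega\in\{0,1\}^I$ write $\omega h=(\omega_ih)_{i\in I}$. For $y\in B_m^I\cup\{\alpha,\beta\}$ and $w\in B_{m'}^J$, define
\[Q(y)=\{y+\omega h:\omega\in\{0,1\}^I\},\qquad D(y,w)=\sum_\omega(-1)^{|\omega|}f(y+\omega h,w),\]
and put $Q^*(y)=Q(y)\setminus\{y\}$. The tensor of the signed sum defining $D(y,w)$ does not depend on $y$. So each difference $D(y,w)-D(y',w)$ has the form $f(\lambda)$ for a relation $\lambda$. To keep track of the variables on which our constructions depend, we use the following subsets of $\cO$:
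\begin{align*}
\cO_0&=\cO\cap\big(Q(\alpha)\cup Q(\beta)\big)^\downarrow,\\
\cO_w&=\cO\cap\big((Q(\alpha)\cup Q(\beta))\times\{w\}\big)^\downarrow,\\
\cO_{y,w}&=\cO\cap\big((Q(\alpha)\cup Q(\beta)\cup Q(y))\times\{w\}\big)^\downarrow.
\end{align*}
They satisfy $\cO_0\subset\cO_w\subset\cO_{y,w}$. We also introduce the enlarged parameter
\[\theta'=\Big(\theta,\big(x_i(e_0+a),x_i(e_0+b),x_i(h)\big)_{i\in I}\Big).\]

\medskip
\noindent\textbf{Step 1. A common value for the boxes at $\alpha$ and $\beta$.} Put $U_\alpha=U_S[Q(\alpha)]$, $U_\beta=U_S[Q(\beta)]$ and $R_w=U_S[\cO_w]$. By~\eqref{basic}, $D(\alpha,w)-D(\beta,w)$ has small rank modulo $U_\alpha+U_\beta+R_w$. Lemma~\ref{rank}(iv) therefore gives $F(w)$ such that
\begin{equation}\label{Fdef}
\begin{aligned}
&F(w)-D(\alpha,w)\text{ is carried by }U_\alpha,\\
&F(w)-D(\beta,w)\text{ has small rank modulo }U_\beta+R_w.
\end{aligned}
\end{equation}
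All the data used here are functions of $\theta'$ and $x(w)\in G_J$, and we choose $F(w)$ to be such a function too. Thus $F$ is a system on $B_{m'}^J$ with parameter $\theta'$.

\medskip
\noindent\textbf{Step 2. Correcting $F$ in the directions of $J$.} Let $R=\sum_wR_w$, the sum being over $B_{m'}^J$. No member of $\cH$ contains $I$. So the substitution $u\mapsto u|_I$, which fixes the points of $Q(\alpha)$ and $Q(\beta)$, maps each $\cO_w$ into $\cO_0$. By Lemma~\ref{resample} there is $S'\supset S$ such that $U_\alpha\cap(U_\beta+R)$ has dimension at most $\eps s$ modulo $U_{S'}[Q(\beta)\cup\cO_0]$. As it lies in $U_\alpha$, it also has dimension at most $\eps s$ modulo
\[W=U_\alpha\cap U_{S'}[Q(\beta)\cup\cO_0].\]
The space $W$ is a function of $\theta'$ alone.

Let $\mu$ be a relation on $B_{m'}^J$, and put $R_\mu=\sum_{w\in\supp\mu}R_w$. By~\eqref{basic} and~\eqref{Fdef}, $F(\mu)$ has small rank modulo each of $U_\alpha+R_\mu$ and $U_\beta+R_\mu$. The intersection of these spaces lies in $(U_\alpha\cap(U_\beta+R))+R_\mu$. So $F(\mu)$ has small rank modulo $W+R_\mu$, by Lemma~\ref{rank}.

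For $v\in G_J$, define
\[U'(\theta',v)=W+\sum_{K\in\cH}\ \sum_{u\in Q(\alpha)\cup Q(\beta)}\ \sum_{c\in S}U\big(\theta,(x(u),v)|_K+c\big),\]
where $x(u)$ is regarded as a point of $G_I$. Then $U'(\theta',x(w))=W+R_w$. Hence $F$ is controlled with respect to $U'$ on the set of popular values of $(\theta',(x_j)_{j\in J})$. Apply Theorem~\ref{correct} in $|J|<n$ variables, and pull the resulting dense set back to $X$. We obtain a system $F'$ on $B_m^J$, with parameter $\theta'$, such that
\begin{equation}\label{Fprime}
F'(\mu)\text{ has small rank for every relation $\mu$ on }B_m^J.
\end{equation}
For $K'\subset J$ and a constant $c'\in G_J$, the space $U'(\theta',x(w|_{K'})+c')$ lies in $W+U_{S''}[\cO_w]$ for a suitable set $S''$ of shifts. Thus part (i) of the theorem shows that, for some $S''$,
\begin{equation}\label{Fclose}
F'(w)-F(w)\text{ has small rank modulo }W+U_{S''}[\cO_w].
\end{equation}

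\medskip
\noindent\textbf{Step 3. The common value serves for every box.} From now on, $y\in B_m^I$ and $w\in B_m^J$. In describing a substitution, we mention only the basis vectors that it moves. Let $\rho$ send $b$ to $y_i-e_0$ in each direction $i\in I$. It fixes the points of $Q(\alpha)$ and $Q(y)$, maps $Q(\beta)$ to $Q(y)$, and maps $\cO_{y,w}$ into itself. By~\eqref{basic} and~\eqref{Fdef}, $F(w)-D(y,w)$ belongs to both
\[\langle Q(\alpha),Q(y),\cO_{y,w}\rangle\qquad\text{and}\qquad\langle Q(\beta),Q(y),\cO_{y,w}\rangle.\]
By Corollary~\ref{subst} it belongs to $\langle Q(y),\cO_{y,w}\rangle$. Lemma~\ref{resample}, with the same $\rho$, shows that $W$ has dimension at most $\eps s$ modulo $U_{S'''}[Q(y)\cup\cO_{y,w}]$ for some $S'''$. Together with~\eqref{Fclose}, this gives
\begin{equation}\label{common}
D(y,w)-F'(w)\in\langle Q(y),\cO_{y,w}\rangle.
\end{equation}

\medskip
\noindent\textbf{Step 4. Defining the correction.} Let $S^*$ be a set of shifts that serves in~\eqref{common}. By Lemma~\ref{rank}(iv), there is $N(y,w)$, carried by $U_{S^*}[\{y\}]$, such that $g(y,w)=f(y,w)-N(y,w)$ satisfies
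\begin{equation}\label{star}
g(y,w)+\sum_{\omega\ne0}(-1)^{|\omega|}f(y+\omega h,w)-F'(w)\in\langle Q^*(y),\cO\rangle.
\end{equation}
The map and the subspaces in~\eqref{common} are functions of $\theta'$ and $x(y,w)$. We choose $N(y,w)$, and hence $g(y,w)$, to be a function of these data.

\medskip
\noindent\textbf{Step 5. Checking the relations.} We show that $g(\lambda)\in\langle\cO\rangle$ for every square $\lambda$ on $B_m^n$. By Lemma~\ref{grids}, the same then holds for all relations.

Suppose first that $\lambda$ has its direction in $J$, so that its four points have the same $y$. Then $g(\lambda)\in\langle y,\cO\rangle$ by~\eqref{basic}. Also $g(\lambda)\in\langle Q^*(y),\cO\rangle$, by~\eqref{star}, \eqref{Fprime} and~\eqref{basic}. The substitution that sends $h$ to $-y_i$ in each direction $i\in I$ fixes $y$ and maps $Q^*(y)$ into $\cO$. So $g(\lambda)\in\langle\cO\rangle$ by Corollary~\ref{subst}.

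Now suppose that $\lambda$ has direction $i\in I$. Its four points have the same $w$, which we suppress. Write $y[v]$ for $y$ with its $i$th coordinate replaced by $v$. Let the points of $\lambda$ be $y$, $y[y_i+e]$, $y[y_i+e']$ and $y[y_i+e+e']$. Put $L_1=\{y[\alpha_i],y[\alpha_i+e]\}$, and for $v\in\{y_i,y_i+e'\}$ define
\[T_v=g(y[v+e])-g(y[v])-f(y[\alpha_i+e])+f(y[\alpha_i]).\]
The four points here form a relation, so~\eqref{basic} gives
\begin{equation}\label{Tone}
T_v\in\langle y[v],y[v+e],L_1,\cO\rangle.
\end{equation}
By~\eqref{star}, $T_v$ differs by an element of $\langle Q^*(y[v]),Q^*(y[v+e]),\cO\rangle$ from
\[D(y[v])-D(y[v+e])+\Big(f(y[v+e])-f(y[v])-f(y[\alpha_i+e])+f(y[\alpha_i])\Big).\]
This expression comes from a sum of two relations, in which the points $y[v]$ and $y[v+e]$ cancel. So~\eqref{basic} also gives
\begin{equation}\label{Ttwo}
T_v\in\langle Q^*(y[v]),Q^*(y[v+e]),L_1,\cO\rangle.
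\end{equation}
Consider the substitution that sends $h$ to $-y[v]_j$ in each direction $j\in I$. It fixes $y[v]$, $y[v+e]$ and both points of $L_1$. It maps $Q^*(y[v])$ into $\cO$, and it maps $Q^*(y[v+e])$ into $\{y[e]\}\cup\cO$. From~\eqref{Tone}, \eqref{Ttwo} and Corollary~\ref{subst} we get $T_v\in\langle y[e],L_1,\cO\rangle$. Consequently
\[g(\lambda)=T_{y_i+e'}-T_{y_i}\in\langle y[e],L_1,\cO\rangle.\]
By~\eqref{basic}, we also have $g(\lambda)\in\langle\{u|_I:u\in\supp\lambda\},\cO\rangle$. The substitution that sends $a$ to $-e_0$ in direction $i$ fixes these four points $u|_I$, and it maps $\{y[e]\}\cup L_1$ into $\{y[e]\}\cup\cO$. Therefore $g(\lambda)\in\langle y[e],\cO\rangle$. By symmetry, $g(\lambda)\in\langle y[e'],\cO\rangle$. Finally, the substitution that sends $e'$ to $0$ in direction $i$ fixes $y[e]$ and maps $y[e']$ into $\cO$. Thus $g(\lambda)\in\langle\cO\rangle$.

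\medskip
\noindent\textbf{Step 6. Freezing the auxiliary variables.} So far $g$ depends on $\theta'$, and we need it to depend only on $\theta$. Let $\rho$ send $a$ and $b$ to $-e_0$, and $h$ to $0$, in each direction of $I$. Among the triples $(\theta,x,x')$ in which $x$ and $x'$ agree on $B_m^n$, a dense set have $(\theta,x)\in X$ and $(\theta,x')\in X$. As in Lemma~\ref{resample}, we may fix $t=x'-x\circ\rho$ so that a dense set of pairs $(\theta,x)$ remains.

At $(\theta,x')$, the components of $\theta'$ other than $\theta$ are the constants $t_i(e_0+a)$, $t_i(e_0+b)$ and $t_i(h)$. Inserting these constants turns $g$ into a system with parameter $\theta$. Its values at $(\theta,x)$ are the old values at $(\theta,x')$. Moreover $x'(u)=x(\rho u)+t(u)$, and $\rho$ maps $\cO$ into itself and fixes the points of $B_m^I$. So this system has both of the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{correct}]
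Take $c(n)=2^n(3+\max_{j<n}c(j))$. Start with the down-set of all subsets of $[n]$, and use Proposition~\ref{onestep} to remove its non-empty members one by one. Each step changes $f(u)$ by an element of $\langle\{u\}^\downarrow\rangle$, so the system stays controlled. We arrive at a system $f'$ on $B_m^n$ that satisfies (i), and for which every $f'(\lambda)$ has small rank modulo $U_0=U_S[\{0\}]$, for some $S$. The space $U_0$ depends only on $\theta$. Let $P_\theta$ be a projection of $V$ onto $U_0^\perp$, and put $g_u=f'_u\circ P_\theta$. Then $g(u)-f'(u)$ is carried by $U_0$, which gives (i) because $0\in\{u\}^\downarrow$. Part (ii) follows from Lemma~\ref{rank}(ii).
\end{proof}

\subsection{Finding the subspaces}

The next lemma supplies the subspaces $U$ in our application. It is proved by dependent random choice. Here $\Theta$ is a single point, which we omit.

\begin{lemma}\label{findU}
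Let $X\subset\Omega_n$ be dense and let $f$ be a system on $B_m^n$. Suppose that for every $x\in X$ and every relation $\lambda$, the map $f(\lambda)(v,\cdot)\in\Mult(Z)$ has small rank for a dense set of $v\in V$. Then, after shrinking $X$, the system $f$ is controlled with respect to some family of subspaces $U(y)\le V^*$ of dimension $O_\eps(s)$.
\end{lemma}

\begin{proof}
We may treat the relations one at a time and add up the resulting families of subspaces. So fix $\lambda$. Let $x\in X$ and $T=f(\lambda)$. By hypothesis, $\rk T(v,\cdot)\le r$ on a set of density at least $p^{-\sigma}$, where $r=O(\eps s)$ and $2\le\sigma=O_\eps(s)$ do not depend on $x$. Call $v$ \emph{bad} if $\rk T(v,\cdot)>r+2\eps s$.

Let $q=\lceil\sigma/(\eps s)\rceil=O_\eps(1)$. Choose $z_1,\dots,z_q\in Z$ uniformly and independently, and let $V_0$ be the intersection of the kernels of the linear maps $T(\cdot,z_j)$. Then
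\[\ex\frac{|V_0|-2|\{v\in V_0:v\text{ is bad}\}|}{|V|}\ge p^{-\sigma-qr}-2p^{-2\sigma-qr}\ge2\eta,\qquad\text{where }\eta=\tfrac14p^{-\sigma-qr}.\]
So with probability at least $\eta$, the space $V_0$ has codimension at most $\log\eta^{-1}$ and at most half of its elements are bad. In that case the restriction of $T$ to $V_0\times Z$ has rank at most $r+2\eps s+1$, which is small. Also, the images of the maps $T(\cdot,z_j)$ span a subspace of $H$ of dimension at most $q\log\eta^{-1}$. Put $l=\lceil q\log\eta^{-1}\rceil+1=O_\eps(s)$. A uniformly random linear map $\pi\colon H\to\F^l$ is injective on that subspace with probability at least $1/2$.

Fix $z_1,\dots,z_q$ and $\pi$ so that all of this holds for a dense set of $x\in X$. Let $U(y)$ be the span of the coordinates of the linear maps $v\mapsto\pi\big(f_u(y)(v,z_j)\big)$, for $u\in B_m^n$ and $j\in[q]$. Suppose that $v$ is annihilated by $U(x(u))$ for all $u\in\supp\lambda$. Then $\pi(T(v,z_j))=0$ for all $j$, and so $v\in V_0$. By Lemma~\ref{rank}(i), $f(\lambda)\in\langle\supp\lambda\rangle$.
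\end{proof}

\section{Putting everything together}\label{sectogether}

We prove that $K_k(s)=O(s)$ by induction on $k$. For $k=1$ this follows from Theorem~\ref{pfr}, since a set of density $\alpha$ contains at least $\alpha^4|G|^3$ additive quadruples. So let $k\ge2$, and assume the bound for fewer variables. Let $\phi\colon A\to H$ be a multi-homomorphism, where $A\subset G_{[k]}$ has density at least $p^{-s}$.

We need a way to record that the maps we construct remain related to $\phi$. For $0\le n\le k$, write $Z_n=G_{n+1}\tdt G_k$. Call a function on $Z_n$ \emph{degenerate} if it is a sum of arbitrary functions, each of which is independent of at least one of the $k-n$ variables. (When $n=k$, this means that it is zero.) For $y\in G_{[n]}$ and $T\in\Mult(Z_n)$, let $\agr(y,T)$ be the largest density of a subset of $\{z:(y,z)\in A\}$ on which $\phi(y,\cdot)-T$ agrees with a degenerate function. When $n=0$ we simply write $\agr(T)$.

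\begin{lemma}\label{agr}
\begin{itemize}
\item[\textbf{(i)}] We have $\agr(y,T')\ge p^{-\rk(T-T')}\agr(y,T)$.
\item[\textbf{(ii)}] Let $w\in G_{[n-1]}$. Let $F\colon G_n\to\Mult(Z_n)$ be affine, with linear part $L\in\Mult(Z_{n-1})$. Then $\agr(w,L)\ge\ex_{v\in G_n}\agr((w,v),F(v))$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), put $N=T-T'$ and take a set that attains $\agr(y,T)$. By averaging, there is $z'$ such that $N(z-z')=0$ for a proportion at least $p^{-\rk N}$ of the points $z$ in that set. At these points $N$ agrees with the degenerate function $N(z)-N(z-z')$. For (ii), take the union of the optimal sets over all $v$, and note that $F(v)(z)-L(v,z)$ does not depend on $v$.
\end{proof}

\begin{lemma}\label{last}
If $t\ge1$ and $\agr(T)\ge p^{-t}$ for some $T\in\Mult(G_{[k]})$, then $\phi$ agrees with a multiaffine map on a subset of $A$ of density $p^{-O(t)}$.
\end{lemma}

\begin{proof}
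Let $A'\subset A$ be a set of density at least $p^{-t}$ on which $\psi=\phi-T$ agrees with a degenerate function. By $k$ applications of the Cauchy--Schwarz inequality and averaging, there exist $a\in G_{[k]}$ and a set $A''$ of density at least $p^{-2^kt}$ such that $(y_I,a_{[k]\setminus I})\in A'$ for all $y\in A''$ and $I\subset[k]$. The alternating sum of a degenerate function over such a box is zero. So on $A''$ we have
\[\psi(y)=-\sum_{I\subsetneq[k]}(-1)^{k-|I|}\psi(y_I,a_{[k]\setminus I}).\]
Each term on the right is constant or is a multi-homomorphism in fewer than $k$ variables. For each non-empty $I\subsetneq[k]$ in turn, apply the inductive hypothesis on the set of popular values of $y_I$, and restrict $A''$ to the points of agreement. At the end $A''$ has density $p^{-O(t)}$, and every term agrees on it with a multiaffine map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
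Let $\eps$ be as in~\eqref{recur}. Put $m_1=2$ and $m_n=m_{n-1}+c(n-1)$, and take $M=m_k$. Write $o$ for a formal point with all coordinates equal to $e_0$.

\begin{claim*}
For each $n\in[k]$ there exist a dense set $X\subset\Omega_n$ and maps $f_u\colon G_{[n]}\to\Mult(Z_n)$, for $u\in B_{m_n}^n$, such that for every $x\in X$
\begin{itemize}
\item[\textbf{(a)}] $f(\lambda)$ has small rank for every relation $\lambda$, and
\item[\textbf{(b)}] $\agr(x(o),f(o))\ge p^{-O_\eps(s)}$.
\end{itemize}
\end{claim*}

We prove the claim by downward induction on $n$. For $n=k$, let every $f_u$ be an arbitrary extension of $\phi$, and let $X$ be the set of grids with $x(B_M^k)\subset A$. The claim then follows from Lemma~\ref{grids}.

Suppose that it holds for some $n\ge2$. Fix $u\in B_{m_n}^{n-1}$, and let $P$ be the set of popular values of $(x(u),x_n(e_0))\in G_{[n-1]}\times G_n$. For a dense set of $w$, the slice $P_w=\{v:(w,v)\in P\}$ is dense. For each such $w$, apply Proposition~\ref{linearize} to the set $P_w$ and the four maps
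\[f_{(u,e_0)}(w,\cdot),\quad f_{(u,e_0+e_1)}(w,\cdot),\quad f_{(u,e_0+e_2)}(w,\cdot),\quad f_{(u,e_0+e_1+e_2)}(w,\cdot).\]
By (a), its hypothesis holds with $r=O(\eps s)$ and with $O_\eps(s)$ in place of $s$. Here $d+1=k-n+1<k$, so $\kappa=O(\eps s)$ by the induction on $k$. We obtain affine maps $F_{u,w}\colon G_n\to\Mult(Z_n)$, which we take to be zero for the remaining $w$. After shrinking $X$, the map
\[f(u,e_0)-F_{u,x(u)}\big(x_n(e_0)\big)\]
has small rank for all $x\in X$. Do this for each $u$ in turn. Let $L_u(w)\in\Mult(G_n\times Z_n)$ be the linear part of $F_{u,w}$.

Let $X'\subset\Omega_{n-1}$ be the set of popular values of $(x_1,\dots,x_{n-1})$, and let $x'\in X'$. The values of $x_n(e_0)$ on the grids of $X$ that extend $x'$ form a dense set $Y\subset G_n$. If $\lambda$ is a relation on $B_{m_n}^{n-1}$, then (a) shows that $\sum_u\lambda(u)F_{u,x'(u)}(v)$ has small rank for all $v\in Y$. Taking differences, we see that $L(\lambda)(v,\cdot)$ has small rank for all $v$ in the dense set $Y-Y$. Also $\agr(x'(o),L(o))\ge p^{-O_\eps(s)}$, by (b) and both parts of Lemma~\ref{agr}.

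We may therefore apply Lemma~\ref{findU} and then Theorem~\ref{correct} to the system $L$ and the set $X'$, with $V=G_n$ and $Z=Z_n$. This gives a system $g$ on $B_{m_{n-1}}^{n-1}$ that satisfies (a) on a dense subset of $X'$. By part (i) of the theorem and Lemma~\ref{rank}(i), $\rk(g(o)-L(o))=O_\eps(s)$. So $g$ satisfies (b) by Lemma~\ref{agr}(i). This proves the claim.

Now take $n=1$. Apply Proposition~\ref{linearize} to the set $\{x(o):x\in X\}$ and the four maps $f_u$, $u\in B_2$. This time $d+1=k$, and $\kappa=K_k(O(\eps s))$. We obtain an affine map $F\colon G_1\to\Mult(Z_1)$ with $\rk(f_o(v)-F(v))=O(\kappa)$ for at least $p^{-O_\eps(s)-O(\kappa)}|G_1|$ elements $v$ of that set. By (b) and Lemma~\ref{agr}, the linear part $T$ of $F$ satisfies $\agr(T)\ge p^{-O_\eps(s)-O(\kappa)}$. Lemma~\ref{last} now gives~\eqref{recur}, with a constant $C_1\ge1$ that depends only on $p$ and $k$.

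Finally, choose $\eps=1/(2C_1^2)$. For $s\ge2C_1^2$, put $s'=s/(2C_1)\ge1$. Then~\eqref{recur} reads
\[\frac{K_k(s)}{s}\le\frac12\cdot\frac{K_k(s')}{s'}+C_2(\eps).\]
For $1\le s\le2C_1^2$ we have $K_k(s)/s\le K_k(2C_1^2)$, which is finite. Iterating, we conclude that $K_k(s)/s\le K_k(2C_1^2)+2C_2(\eps)$ for all $s\ge1$. The theorem follows on taking $s=\max(1,\log\delta^{-1})$.
\end{proof}

\section{Applications}\label{secapps}

\subsection{Approximate homomorphisms into multilinear maps}

\begin{proof}[Proof of Theorem~\ref{tensor}]
Extend $f$ arbitrarily to $G$. Apply Proposition~\ref{linearize} with all four maps equal to $f$ and with $s=r+\log\delta^{-1}$. By Theorem~\ref{main}, $\kappa=O(r)$.
\end{proof}

\subsection{The inverse theorem for the \texorpdfstring{$U^k$}{Uk} norm}

The remaining two deductions follow~\cite[Section 12]{GM}. The partition rank bounds used there are replaced by an averaging argument in the next lemma. For $a\in G^d$ we write $\partial_a=\partial_{a_1}\cdots\partial_{a_d}$, and similarly for $\Delta_a$. The \emph{bias} of a multilinear form $N$ is $\ex_a\chi(N(a))$.

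\begin{lemma}\label{integrate}
Let $p>d\ge1$ and $f\colon G\to\mathbb{D}$. Let $\psi\colon G^d\to\F$ be multiaffine, and put $P(x)=\psi^{\mathrm{ml}}(x,\dots,x)/d!$. If $|\ex_{x,a}\partial_af(x)\chi(-\psi(a))|\ge c>0$, then $\|f\chi(-P)\|_{U^d}\ge c^{O(1)}$.
\end{lemma}

\begin{proof}
We begin with the symmetry argument of Green and Tao~\cite{GT}. Let $\beta$ be a bilinear form, let $b_1,b_2,b_3\colon G\to\mathbb{D}$, and put
\[\gamma=\big|\ex_{u,v}b_1(u)b_2(v)b_3(u+v)\chi(-\beta(u,v))\big|.\]
Apply the Cauchy--Schwarz inequality to duplicate $v$, and substitute $w=u+v+v'$. This gives
\[\gamma^2\le\ex_{w,v,v'}b(w,v)b'(w,v')\chi\big(\beta(v',v)-\beta(v,v')\big)\]
for some $\mathbb{D}$-valued functions $b,b'$. Two more applications show that $\beta(v',v)-\beta(v,v')$ has bias at least $\gamma^8$.

Write $T=\psi^{\mathrm{ml}}$. If we fix $x$ and all but two of the $a_i$, the average in the hypothesis takes the form just considered. By convexity, $T$ differs from each of its transposes by a form of bias at least $c^8$. Let $T^{\mathrm{sym}}$ be the average of $T$ over all permutations of its variables. By subadditivity of analytic rank, $N=T-T^{\mathrm{sym}}$ has bias at least $c^{O(1)}$. Since $\ex_{a'}\chi(N(a-a'))=\bias N$ for every $a$, there is $a'\in G^d$ with
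\[\big|\ex_{x,a}\partial_af(x)\chi\big(N(a-a')-\psi(a)\big)\big|\ge c^{O(1)}.\]
The multilinear part of $\psi(a)-N(a-a')$ is $T^{\mathrm{sym}}(a)=\Delta_aP(x)$. So for some $x$, the average over $a$ of $(f\chi(-P))(x+a_1+\dots+a_d)$, multiplied by $\mathbb{D}$-valued functions that each omit one of the $a_i$, has modulus at least $c^{O(1)}$. By the Cauchy--Schwarz inequality for box norms, this modulus is at most $\|f\chi(-P)\|_{U^d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uk}]
We use induction on $k$. Let $G=\F^n$ and $\widehat f(\xi)=\ex_xf(x)\chi(-\xi\cdot x)$. The case $k=2$ follows from $\|f\|_{U^2}^4\le\max_\xi|\widehat f(\xi)|^2$. For $k\ge3$, the same inequality gives a set $A\subset G^{k-2}$ of density $\delta^{O(1)}$ and a map $\phi\colon A\to G$ with $|\widehat{\partial_af}(\phi(a))|\ge\eta$ on $A$, where $\eta=\delta^{O(1)}$. It is shown in~\cite[Section 12.3]{GM} that such a map respects at least $\alpha^4\eta^8|G|^k$ additive quadruples in each direction inside any subset of $A$ of density $\alpha$. By Lemma~\ref{hered} and Theorem~\ref{main}, $\phi$ agrees with a multiaffine map $\Phi$ on a set of density $\delta^{O(1)}$. Hence
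\[\ex_{x,b\in G,\ a\in G^{k-2}}\partial_b\partial_af(x)\chi(-\Phi(a)\cdot b)=\ex_a\big|\widehat{\partial_af}(\Phi(a))\big|^2\ge\delta^{O(1)}.\]
Lemma~\ref{integrate}, with $d=k-1$, gives a polynomial $P$ of degree at most $k-1$ such that $\|f\chi(-P)\|_{U^{k-1}}\ge\delta^{O(1)}$. Now apply the inductive hypothesis.
\end{proof}

\subsection{The structure of approximate polynomials}

\begin{proof}[Proof of Theorem~\ref{poly}]
We use induction on $d$. When $d=0$, the most common value of $f$ is taken at least $\delta|G|$ times. For $d\ge1$, the hypothesis says that $\Delta_af(x)=\Delta_af(x')$ for a proportion at least $\delta$ of $(a,x,x')\in G^d\times G^2$. So there exist a set $A\subset G^d$ of density at least $\delta/2$ and a map $\phi\colon A\to H$ with $\mathbb{P}_x(\Delta_af(x)=\phi(a))\ge\delta/2$ on $A$. It is shown in~\cite[Section 12.2]{GM} that such a map respects $\Omega(\alpha^5\delta^4)|G|^{d+2}$ additive quadruples in each direction inside any subset of $A$ of density $\alpha$. Lemma~\ref{hered} and Theorem~\ref{main} give a multiaffine map $\Phi\colon G^d\to H$ with
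\[\ex_{\xi\in H^*}\ \ex_{x,a}\chi\big(\xi(\Delta_af(x)-\Phi(a))\big)=\mathbb{P}_{x,a}\big(\Delta_af(x)=\Phi(a)\big)\ge\delta^{O(1)}.\]
Put $P(x)=\Phi^{\mathrm{ml}}(x,\dots,x)/d!$. For each $\xi$, apply Lemma~\ref{integrate} to the function $\chi(\xi\circ f)$ and the form $\xi\circ\Phi$. By convexity,
\[\mathbb{P}_{x,a}\big(\Delta_a(f-P)(x)=0\big)=\ex_\xi\big\|\chi(\xi\circ(f-P))\big\|_{U^d}^{2^d}\ge\delta^{O(1)}.\]
The inductive hypothesis, applied to $f-P$, completes the proof.
\end{proof}

\end{document}
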